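\documentclass{amsart}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Gor}{\mathrm{Gor}}
\newcommand{\crk}{\mathrm{cr}}
\newcommand{\init}{\mathrm{in}}

\begin{document}

\title[The Dimension of the Gorenstein Locus]{The Dimension of the Gorenstein Locus and the Cactus Rank of Forms of Large Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a smooth variety of dimension $n\geq 3$, we bound the dimension of the family of subschemes of length $r$ and Cohen--Macaulay type at most $\tau$. For every $n$ and $\tau$ the bound is asymptotically sharp in $r$. In particular, the Gorenstein locus of the Hilbert scheme of $r$ points has dimension asymptotic to $(2^{n-1}-1)r$. From this we determine the generic cactus rank asymptotically in the degree: a general form of degree $d$ in $n+1$ variables has cactus rank $2^{1-n}\binom{n+d}{n}+O(d^{n-1})$. We obtain the corresponding formula for several forms at once and for high degree embeddings of any smooth projective variety.
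\end{abstract}

\maketitle

\section{Introduction}

Fix a smooth quasi-projective variety $X$ of dimension $n$ over an algebraically closed field $k$ of characteristic zero. The Gorenstein subschemes of $X$ of length $r$ form an open subset
\[\Gor_r(X)\subset\Hilb_r(X)\]
of the Hilbert scheme, called the {\it Gorenstein locus}. We ask for its dimension.

This number matters for the following variant of Waring's Problem. The {\it cactus rank} $\crk(F)$ of a form $F\in k[x_0,\ldots,x_n]$, or {\it scheme length} in \cite{IK}, is the least length of a finite scheme $Z\subset\PP^n$ whose ideal annihilates $F$. A scheme of least length is Gorenstein \cite{BB}. If $Z$ is required to be reduced one gets the Waring rank, whose generic value was found by Alexander and Hirschowitz \cite{AH95}. Bernardi and Ranestad \cite[Question 1]{BR} asked for the cactus rank $\crk(n,d)$ of a general form of degree $d$, and this is called a major open problem in \cite{BJMR}. The answer is also a ceiling for the lower bounds on border rank which linear rank methods can prove, see \cite{Buc}.

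For $n\leq 3$ the Gorenstein locus has dimension $nr$ and all of its points are smoothable, see \cite{Fog,KM}. The same is true in every dimension when $r\leq 13$ \cite{CJN}. For $n\geq4$ and large $r$, Iarrobino's compressed algebras \cite{Iar} give families of dimension larger than $nr$. Further components and singularities are studied in \cite{Sza,Osz}. The whole Hilbert scheme has dimension of order $r^{2-2/n}$ \cite{BI}. As far as we know, however, the leading term of $\dim\Gor_r(X)$ has not been found for any $n\geq4$. The same holds for $\crk(n,d)$ with $n\geq4$ fixed and $d$ large, where a factor of two separates the catalecticant lower bound from the upper bound of \cite{BR}. In this paper we find both leading terms and the order of both error terms. We do not determine the exact values.

Our method comes from the computation of the Waring rank of monomials by Carlini, Catalisano and Geramita \cite{CCG}. Given an apolar ideal $I$ and a variable $y$, they pass to $I:y$, cut with $y=0$, and recover the length by adding up the contributions of all degrees. We apply the same two operations with every power of $y$, and we apply them to a family of apolar ideals together with its tangent vectors. The colengths of the ideals $(I:y^j)+(y)$ add up to the length of the scheme, while the colengths of their squares modulo $y$ bound the number of parameters. These squares live in $n-1$ variables, and the loss of one variable gives the missing factor of two.

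The argument is not confined to Gorenstein schemes. In Theorem \ref{mainthm} we show that, for $n\geq3$, the schemes of length $r$ and type at most $\tau$ form a family of dimension
\[\Bigl(\bigl(1+\tau^{\frac1{n-1}}\bigr)^{n-1}-\tau\Bigr)r-O\bigl(r^{1-\frac1n}\bigr).\]
The families which reach this value are Iarrobino's, and what is new is the upper bound. For $n\geq4$ we get, in Corollaries \ref{gorcor} and \ref{formscor},
\[\dim\Gor_r(X)=(2^{n-1}-1)r-\Theta\bigl(r^{1-\frac1n}\bigr),\qquad
\crk(n,d)=\frac{1}{2^{n-1}}\binom{n+d}{n}+\Theta(d^{n-1}).\]
Corollary \ref{anyXcor} extends the leading term of the second formula to several forms and to all smooth projective varieties.

\section{Basic facts}

Throughout, $\tau$ is a positive integer, $T=k[y_1,\ldots,y_n]$ and $\mm=(y_1,\ldots,y_n)$. We write $\ell(M)=\dim_kM$, and all loci carry their reduced structure. Implied constants depend only on $n$ and $\tau$. For $n\geq2$ we set
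\begin{equation}\label{kappa}
\kappa_n=\bigl(1+\tau^{\frac1{n-1}}\bigr)^{n-1}=\sum_{i=0}^{n-1}\binom{n-1}{i}\tau^{1-\frac{i}{n-1}}.
\end{equation}
Thus $\kappa_n=2^{n-1}$ when $\tau=1$.

The {\it type} of a finite scheme $\mathrm{Spec}\,A$ is the least number of generators of the $A$-module $A^*=\mathrm{Hom}_k(A,k)$. Equivalently, it is the largest socle dimension of a local factor of $A$. We denote by $H_r^\tau(X)\subset\Hilb_r(X)$ the locus of schemes of type at most $\tau$, so that $H^1_r(X)=\Gor_r(X)$.

We use apolarity in its affine form. By a {\it functional} we mean a $k$-linear map $\lambda:T^\tau\to k$, that is, a tuple $(\lambda_1,\ldots,\lambda_\tau)$ of elements of $T^*$. An element $g\in T$ acts by $(g\lambda)(v)=\lambda(gv)$. The two kernels of the pairing $(g,v)\mapsto\lambda(gv)$ are the ideal and the submodule
\[\lambda^\perp=\{g\in T: g\lambda=0\},\qquad N(\lambda)=\{v\in T^\tau:\lambda(Tv)=0\}.\]
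They have the same colength $\ell(T\lambda)$, which we call the {\it rank} of $\lambda$. Notice that
\[(g\lambda)^\perp=\lambda^\perp:g\qquad\text{and}\qquad N(g\lambda)=N(\lambda):g.\]

Let $\Lambda_r(n)$ be the set of functionals of rank $r$. If $I$ has colength $r$ and $\lambda_1,\ldots,\lambda_\tau\in(T/I)^*$, then $\lambda^\perp/I$ is the orthogonal of the submodule generated by the $\lambda_i$. So $\lambda^\perp=I$ exactly when the $\lambda_i$ generate $(T/I)^*$. This makes $\Lambda_r(n)$ an open subset of a vector bundle of rank $\tau r$ over $\Hilb_r(\Aff^n)$, with image $H_r^\tau(\Aff^n)$. Hence
\begin{equation}\label{bundle}
\dim\Lambda_r(n)=\dim H_r^\tau(\Aff^n)+\tau r.
\end{equation}
The same construction on $X$ shows that $H^\tau_r(X)$ is open in $\Hilb_r(X)$.

Each value $\lambda(v)$ is a regular function on $\Lambda_r(n)$. A tangent vector at $\lambda$ consists of a first order deformation $I_\epsilon\subset T[\epsilon]$ of $I=\lambda^\perp$ and a functional $\lambda+\epsilon\mu$ annihilated by $I_\epsilon$. If $\mu=0$, then $I_\epsilon\subset I[\epsilon]$. Both ideals have colength $2r$, so they are equal and the tangent vector is zero. We may therefore identify a tangent vector with the functional $\mu$.

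The first lemma is the usual description of the tangent space to a determinantal locus. For graded Gorenstein algebras see \cite[Chapter 3]{IK}.

\begin{lem}\label{tangentlemma}
Let $g\in T$ and let $W\subset\Lambda_r(n)$ be a locally closed set on which the rank of $g\lambda$ is constant. If $\mu$ is tangent to $W$ at $\lambda$, then $g\mu$ vanishes on the submodule $(\lambda^\perp:g)\,(N(\lambda):g)$.
\end{lem}
\begin{proof}
Let $s$ be the rank in question. Choose $u_1,\ldots,u_s\in T$ and $v_1,\ldots,v_s\in T^\tau$ such that $\Delta=\det(\lambda(gu_iv_j))_{1\leq i,j\leq s}\neq0$. Take $u_0\in\lambda^\perp:g$ and $v_0\in N(\lambda):g$. The function
\[\lambda'\longmapsto\det\bigl(\lambda'(gu_iv_j)\bigr)_{0\leq i,j\leq s}\]
is identically zero on $W$. At $\lambda$ the row and the column of index $0$ vanish, so its derivative in the direction $\mu$ is $\mu(gu_0v_0)\Delta$. Hence $\mu(gu_0v_0)=0$.
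\end{proof}

Next we estimate the colength of such a product. Part (i) below is an elementary analogue, for colengths, of Teissier's Minkowski inequality for multiplicities \cite{Tei}. We fix a monomial order, and call a monomial {\it standard} for an ideal $J$ if it is not in the initial ideal $\init(J)$.

\begin{lem}\label{productlemma}
Let $R=k[y_1,\ldots,y_m]$, with $m\geq2$, and let $J\subset R$ be an ideal of colength $s$.
\begin{enumerate}
\item[(i)] If $M\subset R^\tau$ is a submodule of colength $s$, then
\[\ell(R^\tau/JM)\leq\bigl(1+\tau^{\frac1m}\bigr)^m s.\]
\item[(ii)] If, for some $i$, exactly $q$ standard monomials of $J$ are not divisible by $y_i$, then
\[\ell(R/J^2)\leq 2^ms-q.\]
\end{enumerate}
\end{lem}
\begin{proof}
Extend the order to $R^\tau$. Since $\init(J)\,\init(M)\subset\init(JM)$ and $\init(J)^2\subset\init(J^2)$, we may assume that $J$ is monomial and that $M=K_1\oplus\cdots\oplus K_\tau$, where the $K_i$ are monomial ideals whose colengths add up to $s$.

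For a monomial ideal $K$ of finite colength and $u\in\mathbb{R}_{\geq0}^{m-1}$ set
\[h_K(u)=\min\bigl\{b\geq0: y_1^{\lfloor u_1\rfloor}\cdots y_{m-1}^{\lfloor u_{m-1}\rfloor}y_m^b\in K\bigr\}.\]
Then $\ell(R/K)=\int h_K(u)\,du$. Let $0<\theta<1$. Since $\lfloor\theta u_i\rfloor+\lfloor(1-\theta)u_i\rfloor\leq\lfloor u_i\rfloor$, we have
\[h_{JK}(u)\leq h_J(\theta u)+h_K((1-\theta)u).\]
Integrating, and summing over $K=K_1,\ldots,K_\tau$, we get
\[\ell(R^\tau/JM)\leq\bigl(\tau\theta^{1-m}+(1-\theta)^{1-m}\bigr)s.\]
For $z=\tau^{1/m}$ and $\theta=z/(1+z)$ the coefficient of $s$ is $z(1+z)^{m-1}+(1+z)^{m-1}=(1+z)^m$. This proves (i).

For (ii), as $J$ is now monomial, we can renumber the variables so that $i=1$. Each vector in $\mathbb{N}^{m-1}$ can be written uniquely as $2a+\delta$, with $a\in\mathbb{N}^{m-1}$ and $\delta\in\{0,1\}^{m-1}$, and
\[h_{J^2}(2a+\delta)\leq h_J(a)+h_J(a+\delta).\]
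The sum of the right hand side over $a$ is at most $2s$ for each of the $2^{m-1}$ vectors $\delta$. For $\delta=(1,0,\ldots,0)$ it is $2s-q$.
\end{proof}

The estimates in the opposite direction all come from the following count. It is the one behind compressed algebras \cite{Iar} and, for $\tau=1$, behind the upper bound of \cite{BR}.

\begin{lem}\label{locallemma}
For $n\geq2$ and $e\geq0$ let $z=\tau^{1/(n-1)}$, $i=\lceil ez/(1+z)\rceil$ and
\[b(e)=\binom{n+i-1}{n}+\tau\binom{n+e-i}{n}.\]
A functional vanishing on $\mm^{e+1}T^\tau$ has rank at most $b(e)$. Moreover,
\[b(e)=\frac{\tau}{\kappa_n}\binom{n+e}{n}+O(e^{n-1}).\]
\end{lem}
\begin{proof}
The space $T\lambda$ is spanned by $\mm^i\lambda$ and by the products of $\lambda$ with the $\binom{n+i-1}{n}$ monomials of degree less than $i$. The elements of $\mm^i\lambda$ vanish on $\mm^{e+1-i}T^\tau$, so $\ell(\mm^i\lambda)\leq\tau\binom{n+e-i}{n}$. For the last assertion, the coefficient of $e^n/n!$ in $b(e)$ is
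\[\frac{z^n+\tau}{(1+z)^n}=\frac{\tau}{(1+z)^{n-1}}=\frac{\tau}{\kappa_n}.\qedhere\]
\end{proof}

Finally, we reduce our problem to schemes supported at one point.

\begin{rem}\label{onepointREM}
Let $P_r\subset\Lambda_r(n)$ be the closed set of those $\lambda$ for which $\lambda^\perp$ is supported at a single, arbitrary, point. For a partition $\pi=(r_1,\ldots,r_t)$ of $r$, let $H_\pi\subset H^\tau_r(X)$ be the locus of schemes whose connected components have lengths $r_1,\ldots,r_t$. The Hilbert--Chow morphism maps $H_\pi$ onto an $nt$-dimensional set of cycles. Each fibre is the bijective image of a product of $t$ loci of schemes with a prescribed one point support. As $X$ is smooth, these loci are the same as those at the origin of $\Aff^n$, and they have dimensions $\dim P_{r_i}-n-\tau r_i$. Thus
\begin{equation}\label{partition}
\dim H_\pi+\tau r=\sum_{i=1}^t\dim P_{r_i}.
\end{equation}
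In particular $\dim H_r^\tau(X)$ depends only on $n$, $\tau$ and $r$. It increases with $r$, because $\dim P_1=n+\tau$.
\end{rem}

\section{Main result and applications}

\begin{thm}\label{mainthm}
Let $X$ be a smooth quasi-projective variety of dimension $n\geq3$. There is a constant $C$, depending only on $n$ and $\tau$, such that for all $r\geq1$
\[(\kappa_n-\tau)\,r-Cr^{1-\frac1n}\ \leq\ \dim H^\tau_r(X)\ \leq\ (\kappa_n-\tau)\,r.\]
\end{thm}
\begin{proof}
We prove the upper bound first, by induction on $n$. By Remark \ref{onepointREM} it is enough to show that $\dim P_r\leq\kappa_nr$ for all $r$. What we need from dimension $n-1$ is the inequality
\begin{equation}\label{induction}
\dim\Lambda_s(n-1)\leq(\kappa_n-1)s.
\end{equation}
For $n=3$ it follows from \eqref{bundle}, since $\dim\Hilb_s(\Aff^2)=2s$ by \cite{Fog} and $\kappa_3-1=\tau+2\sqrt\tau\geq\tau+2$. For $n>3$ the inductive hypothesis gives $\dim\Lambda_s(n-1)\leq\kappa_{n-1}s$, and comparing the sums \eqref{kappa} term by term gives $\kappa_{n-1}\leq\kappa_n-1$.

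Set $y=y_n$ and $R=T/(y)$. The functionals in $\Lambda_r(n)$ which are killed by a power of $y$ fall into finitely many locally closed strata, according to the ranks $r_j$ of the functionals $y^j\lambda$. Every element of $P_r$ is a translate, in the direction of $y$, of an element of one of these strata. So it is enough to show that $\dim W+1\leq\kappa_nr$ for each stratum $W$.

Fix $W$, and let $p$ be the largest index with $r_p\neq0$. Take $\lambda\in W$ and set $I=\lambda^\perp$ and $N=N(\lambda)$. Let $J_j\subset R$ and $M_j\subset R^\tau$ be the images of $I:y^j$ and of $N:y^j$. We have short exact sequences
\[0\longrightarrow\frac{T}{I:y^{j+1}}\stackrel{y}{\longrightarrow}\frac{T}{I:y^j}\longrightarrow\frac{R}{J_j}\longrightarrow0,\]
\[0\longrightarrow\frac{T^\tau}{N:y^{j+1}}\stackrel{y}{\longrightarrow}\frac{T^\tau}{N:y^j}\longrightarrow\frac{R^\tau}{M_j}\longrightarrow0.\]
Both $I:y^j$ and $N:y^j$ have colength $r_j$. Hence $J_j$ and $M_j$ have the same colength $s_j=r_j-r_{j+1}$, and
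\[s_0+\cdots+s_p=r,\qquad s_p=r_p\geq1.\]

The functional $y^p\lambda$ is killed by $y$, so it is a functional on $R^\tau$ of rank $s_p$. This defines a map
\[\phi:W\longrightarrow\Lambda_{s_p}(n-1).\]
It is a morphism. Indeed, multiplication by $y^p$ on $T/I$ has constant rank along $W$, so its images $y^p(T/I)\cong T/(I:y^p)$ form a flat family.

Let $V$ be the tangent space at $\lambda$ to the fibre of $\phi$. Every $\mu\in V$ satisfies $y^p\mu=0$. Thus the subspaces $V_j=\{\mu\in V:y^j\mu=0\}$ form a filtration
\[0=V_0\subset V_1\subset\cdots\subset V_p=V.\]
If $\mu\in V_{j+1}$, then $y^j\mu$ vanishes on $yT^\tau$. By Lemma \ref{tangentlemma} it also vanishes on $(I:y^j)(N:y^j)$. Therefore $\mu\mapsto y^j\mu$ embeds $V_{j+1}/V_j$ in the dual of $R^\tau/J_jM_j$. It follows that the local dimension of $W$ at $\lambda$ satisfies
\begin{equation}\label{key}
\dim_\lambda W\leq\dim\Lambda_{s_p}(n-1)+\sum_{j=0}^{p-1}\ell(R^\tau/J_jM_j).
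\end{equation}
Now $R$ has $n-1$ variables. So \eqref{induction} and Lemma \ref{productlemma}(i) give
\[\dim_\lambda W\leq(\kappa_n-1)s_p+\kappa_n\sum_{j=0}^{p-1}s_j\leq\kappa_nr-1,\]
and the upper bound is proved.

For the lower bound we may assume that $r$ is large. Let $e$ be the largest integer with $b(e)\leq r$. Then $e=O(r^{1/n})$ and $r<b(e+1)$, so Lemma \ref{locallemma} yields
\[\tau\binom{n+e}{n}\geq\kappa_nr-O\bigl(r^{1-\frac1n}\bigr).\]
The left hand side is the dimension of the space of functionals vanishing on $\mm^{e+1}T^\tau$, and all of these have rank at most $r$. Hence $\dim\Lambda_s(n)\geq\tau\binom{n+e}{n}$ for some $s\leq r$. By Remark \ref{onepointREM} and \eqref{bundle},
\[\dim H_r^\tau(X)\geq\dim H_s^\tau(\Aff^n)\geq\tau\binom{n+e}{n}-\tau r,\]
which gives the lower bound.
\end{proof}

\begin{rem}
The upper bound fails for surfaces, where $\kappa_2-\tau=1$ while $H_r^\tau(X)$ has dimension $2r$. For $n=3$ and $\tau=1$ it is the known value $3r$, obtained here without the Pfaffian structure of Gorenstein ideals of codimension three.
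\end{rem}

\begin{rem}
Using Lemma \ref{tangentlemma} only for $g=1$, and Lemma \ref{productlemma} in $n$ variables, one gets $\kappa_{n+1}$ in place of $\kappa_n$. For $\tau=1$ this amounts to the classical description of the tangent space to the Gorenstein locus by $I/I^2$, see \cite{IE}, and it gives $(2^n-1)r$. The colon ideals are what make the bound sharp. The chain of ideals $(I:y^j)+(y)$ also appears in the study of Lefschetz properties, see \cite{HW}.
\end{rem}

The rest of the paper draws consequences from Theorem \ref{mainthm} and from \eqref{key}.

\subsection{Dimension of the Gorenstein locus}

For Gorenstein schemes in dimension at least four, the error term in Theorem \ref{mainthm} has the right order.

\begin{cor}\label{gorcor}
Let $n\geq4$ and $\tau=1$. Then $\dim P_r\leq2^{n-1}r-r^{1-\frac1n}$, and
\[(2^{n-1}-1)r-Cr^{1-\frac1n}\ \leq\ \dim\Gor_r(X)\ \leq\ (2^{n-1}-1)r-r^{1-\frac1n}.\]
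\end{cor}
\begin{proof}
The lower bound is part of Theorem \ref{mainthm}. The upper bound follows from the bound on $\dim P_r$ and from \eqref{partition}, since $\sum r_i^{1-1/n}\geq r^{1-1/n}$.

To bound $\dim P_r$ we keep the notation of the proof of Theorem \ref{mainthm}. Suppose that $\lambda\in W$ is supported at the origin and that
\begin{equation}\label{choice}
\ell\bigl(T/(I+(y_n))\bigr)\leq\ell\bigl(T/(I+(y_1))\bigr).
\end{equation}
Let $B$ be the set of monomials $uy^j$, where $0\leq j\leq p$ and $u$ is standard for $J_j$. Since $y^j(T/I)/y^{j+1}(T/I)\cong R/J_j$, the set $B$ is a basis of $T/I$. Since $J_j\subset J_{j+1}$, every divisor of an element of $B$ is in $B$.

Let $c_i$ be the number of elements of $B$ not divisible by $y_i$. Viewing $B$ in $\mathbb{N}^n$, this is the size of its projection along the $i$-th axis. The Loomis--Whitney inequality \cite{LW} says that the product of the sizes of these $n$ projections is at least $|B|^{n-1}=r^{n-1}$. Now $c_n=s_0$ is the left hand side of \eqref{choice}. The right hand side is at most $c_1$, because $B$ spans $T/I$. So $c_n\leq c_1$, and there is an index $i<n$ with $c_i\geq r^{1-1/n}$.

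Write $c_i=q_0+\cdots+q_p$, where $q_j$ counts the standard monomials of $J_j$ not divisible by $y_i$. As $\tau=1$ we have $M_j=J_j$. As $n-1\geq3$, Theorem \ref{mainthm} gives $\dim\Lambda_{s_p}(n-1)\leq2^{n-2}s_p$. Moreover $q_p+1\leq2s_p\leq2^{n-2}s_p$. Thus \eqref{key} and Lemma \ref{productlemma}(ii) give
\[\dim_\lambda W+1\leq\sum_{j=0}^p(2^{n-1}s_j-q_j)\leq2^{n-1}r-r^{1-\frac1n}.\]

Let $W^\circ$ be the open subset of $W$ where the local dimension is at most $2^{n-1}r-r^{1-1/n}-1$. It is stable under translations in $y_1,\ldots,y_{n-1}$. Any element of $P_r$, once moved to the origin, satisfies \eqref{choice} after possibly exchanging $y_1$ and $y_n$. Hence $P_r$ is covered by the translates of the finitely many sets $W^\circ$ in the direction of $y$, together with their images under this exchange. The bound on $\dim P_r$ follows.
\end{proof}

\subsection{On the large components of the Hilbert scheme}

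The upper bound in Theorem \ref{mainthm} has no error term, so it can be used when $\tau$ grows with $r$.

\begin{cor}
Let $n\geq3$ and let $Y$ be an irreducible component of $\Hilb_r(X)$ containing a scheme of type $\tau$. Then
\[\dim Y\leq(\kappa_n-\tau)r\leq(2^{n-1}-1)\,\tau^{\frac{n-2}{n-1}}\,r.\]
In particular, there is $c>0$, depending only on $n$, such that every scheme on a component of maximal dimension has type at least $c\,r^{1-1/n}$.
\end{cor}
\begin{proof}
The open set $H_r^\tau(X)$ meets $Y$, and this gives the first inequality. The second follows from \eqref{kappa}. For the last assertion use that $\dim\Hilb_r(X)\geq a\,r^{2-2/n}$ for some $a>0$ depending only on $n$, see \cite{BI}.
\end{proof}

On a threefold, for example, the bound reads $\dim Y\leq(1+2\sqrt\tau)r$.

\subsection{On the cactus rank of the generic form}

From now on $X$ is projective and $L$ is a very ample line bundle on $X$. The {\it span} $\langle Z\rangle$ of a finite scheme $Z\subset X$ is the image of
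\[H^0(Z,L|_Z)^*\longrightarrow H^0(X,L)^*.\]
The cactus rank $\crk(F_1,\ldots,F_\tau)$ of elements $F_i\in H^0(X,L)^*$ is the least length of a scheme whose span contains all of them. This is the rank attached to the Grassmann cactus varieties, see \cite{Buc}. For $X=\PP^n$ and $L=\mathcal{O}(d)$ the space $H^0(X,L)^*$ is that of forms of degree $d$. In this case $F\in\langle Z\rangle$ exactly when the ideal of $Z$ annihilates $F$, so we recover the definition in the Introduction.

\begin{cor}\label{lowercor}
If $n\geq3$ and $F_1,\ldots,F_\tau\in H^0(X,L)^*$ are general, then
\[\crk(F_1,\ldots,F_\tau)\geq\frac{\tau}{\kappa_n}\,h^0(X,L).\]
If $n\geq4$ and $\tau=1$, then the lengths $r_1,\ldots,r_t$ of the connected components of any scheme computing the cactus rank satisfy
\[h^0(X,L)\leq\sum_{i=1}^t\bigl(2^{n-1}r_i-r_i^{1-\frac1n}\bigr).\]
\end{cor}
\begin{proof}
We first recall why a scheme $Z=\mathrm{Spec}\,A$ computing the cactus rank has type at most $\tau$, see \cite{BB,BBG}. Trivialize $L|_Z$ and lift the $F_i$ to $A^*$. The lifts generate a submodule of the form $(A/K)^*$, for an ideal $K$. The span of $\mathrm{Spec}\,A/K$ still contains the $F_i$, so $K=0$ by minimality.

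For each partition $\pi$, consider the vector bundle on $H_\pi$ with fibre $(H^0(Z,L|_Z)^*)^\tau$ over $Z$, and its natural morphism to $(H^0(X,L)^*)^\tau$. Cactus ranks are at most $h^0(X,L)$, so only finitely many partitions matter. A general tuple lies in the image of one of these morphisms only if that morphism is dominant. In that case \eqref{partition} gives
\[\tau\,h^0(X,L)\leq\sum_{i=1}^t\dim P_{r_i}.\]
Now apply the bounds on $\dim P_{r_i}$ found in Theorem \ref{mainthm} and in Corollary \ref{gorcor}.
\end{proof}

For forms this shows that the bound of Bernardi and Ranestad is asymptotically sharp.

\begin{cor}\label{formscor}
For $n\geq3$ and $d\geq1$,
\[\frac{1}{2^{n-1}}\binom{n+d}{n}\ \leq\ \crk(n,d)\ \leq\ \frac{1}{2^{n-1}}\binom{n+d}{n}+O(d^{n-1}).\]
For $n\geq4$ there is $c>0$, depending only on $n$, such that $\crk(n,d)$ exceeds the lower bound by at least $c\,d^{n-1}$, and such that every scheme computing the cactus rank of a general form has a connected component of length at least $c\,d^n$.
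\end{cor}
\begin{proof}
The lower bound is Corollary \ref{lowercor}. The upper bound is that of \cite{BR}. Indeed, restriction identifies $H^0(\PP^n,\mathcal{O}(d))$ with $T/\mm^{d+1}$. So a form is a functional $\lambda$ vanishing on $\mm^{d+1}$, and it lies in the span of the scheme defined by $\lambda^\perp$. This scheme has length at most $b(d)$ by Lemma \ref{locallemma}.

Let $n\geq4$ and $r=\crk(n,d)$, which has order $d^n$. Let $r_1\geq\cdots\geq r_t$ be the lengths of the components of a scheme computing the cactus rank of a general form. Corollary \ref{lowercor} and the upper bound give
\[r^{1-\frac1n}\leq r\,r_1^{-\frac1n}\leq\sum_{i=1}^tr_i^{1-\frac1n}\leq2^{n-1}r-\binom{n+d}{n}=O(d^{n-1}).\]
Thus $2^{n-1}r-\binom{n+d}{n}$ has order exactly $d^{n-1}$, and $r_1^{1/n}$ is at least a positive multiple of $d$.
\end{proof}

\begin{rem}
The following table concerns general forms in five variables, so $n=4$. It lists the catalecticant lower bound $\binom{4+\lfloor d/2\rfloor}{4}$, the lower bound of Corollary \ref{formscor}, the upper bound $b(d)$ of \cite{BR}, and the Waring rank.
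\[\begin{array}{c|c|c|c|c}
d & \text{catalecticant} & \text{new lower bound} & b(d) & \text{Waring rank}\\ \hline
11 & 126 & 171 & 252 & 273\\
21 & 1001 & 1582 & 2002 & 2530\\
51 & 23751 & 42632 & 47502 & 68211\\
101 & 316251 & 597529 & 632502 & 956046
\end{array}\]
\end{rem}

\subsection{Cactus rank on other varieties}

On $\PP^n$ a single fat point gave the upper bound. On an arbitrary variety we use many fat points of a fixed multiplicity. We write $\deg_L X$ for the degree of $X$ in the embedding given by $L$.

\begin{cor}\label{anyXcor}
Let $X$ be a smooth projective variety of dimension $n\geq3$ and let $L$ be very ample. As $d\to\infty$, both the generic and the maximal cactus rank of $\tau$ elements of $H^0(X,L^{d})^*$ are asymptotic to
\[\frac{\tau}{\bigl(1+\tau^{\frac1{n-1}}\bigr)^{n-1}}\cdot\frac{\deg_LX}{n!}\,d^n.\]
\end{cor}
\begin{proof}
Set $h=h^0(X,L^d)$, which is asymptotic to $(\deg_LX)\,d^n/n!$. By Corollary \ref{lowercor} the generic value is at least $\tau h/\kappa_n$. It remains to bound the maximal value.

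We use the asymptotic theorem of Alexander and Hirschowitz \cite{AH00}: for each $e$ there is $d_0$ such that, for $d\geq d_0$ and for a general union $Y\subset X$ of any number of fat points of multiplicity $e+1$, the restriction map $H^0(X,L^d)\to H^0(Y,L^d|_Y)$ has maximal rank. Take $t=\lceil h/\binom{n+e}{n}\rceil$ points. The restriction map is then injective, so any $F_1,\ldots,F_\tau$ lift to $H^0(Y,L^d|_Y)^*$.

After trivializing $L^d|_Y$ and choosing local coordinates, the lifts give at each point a functional $\lambda$ vanishing on $\mm^{e+1}T^\tau$. By Lemma \ref{locallemma} the ideal $\lambda^\perp$ defines a subscheme of that fat point of length at most $b(e)$. The span of the union of these $t$ schemes contains all the $F_i$. Hence
\[\limsup_{d\to\infty}\ \frac{\max\crk(F_1,\ldots,F_\tau)}{h}\leq\frac{b(e)}{\binom{n+e}{n}}\]
for every $e$. The right hand side tends to $\tau/\kappa_n$ as $e\to\infty$.
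\end{proof}

For example, a general form of multidegree $(d,\ldots,d)$ on $(\PP^1)^n$, with $n\geq3$, has cactus rank asymptotic to $d^n/2^{n-1}$, while its rank is at least $(d+1)^n/(n+1)$. On any $X$ the middle catalecticant matrix has size asymptotic to $h^0(X,L^d)/2^n$. So, by Corollary \ref{anyXcor} and the cactus barrier of \cite{Buc}, no linear rank method on a high degree embedding of $X$ can prove a border rank bound above $2+o(1)$ times that size.

\end{document}
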